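# Strong anisotropy in the Hwa–Kardar equation: The structure factor mode by mode and the limits of the Gaussian approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Strongly anisotropic surfaces are often analyzed with an Ansatz in which the inverse structure factor is a sum of two powers, one for each substrate direction. We determine rigorously how far it holds for the two-dimensional Hwa–Kardar equation at any nonzero coupling. At each small wave vector, for all times and uniformly in system size, the structure factor lies within constant factors of $\min\{t,(|k_x|^{6/5}+k_y^2)^{-1}\}$. However, no additive formula is asymptotically exact, because the cusp that it predicts at $k_x=0$ is absent. On large square substrates we prove two further departures from the accepted picture. The lowest modes of a one-dimensional spectrum violate the predicted scaling, and the mean response decays as a Gaussian with dynamic exponent $1$ instead of $6/5$.

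## I. Introduction

Many driven systems show power-law correlations throughout whole regions of parameter space, a property known as generic scale invariance [1]. Surfaces with conserved dynamics and nonconserved noise are a standard example. When the driving selects a direction, the scaling exponents can differ along the two substrate axes. This is called strong anisotropy (SA).

Vivo, Nicoli, and Cuerno [2] proposed to describe SA through the following Ansatz for the structure factor, or power spectral density (PSD):

$$S(\mathbf k)\sim\frac1{|k_x|^{2\tilde\alpha_x}+\nu|k_y|^{2\tilde\alpha_y}}.\tag{1}$$

It is exact for a family of linear equations. Their nonlinear test case was the Hwa–Kardar (HK) equation for running sand piles, for which the renormalization group predicts $2\tilde\alpha_x=6/5$ and $2\tilde\alpha_y=2$ [3]. They compared simulations with a Gaussian approximation, namely the linear equation with relaxation rate $\nu_x|k_x|^{6/5}+\nu_yk_y^2$. One of the one-dimensional PSDs deviated from the prediction, and they attributed this to slow convergence with system size.

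The Ansatz was later tested on other nonlinear equations [4]. The HK exponents also appear in the theory of flocks [5], where a transverse cubic current has since been found to lead to a different fixed point [6]. These studies rely on renormalization and simulation. The rigorous results of Ref. [7] on two-dimensional Burgers equations concern conserved noise, for which the stationary state is explicit. We know of no published rigorous estimate of the HK structure factor at a given wave vector. Exponents for the fluctuations of block averages would not provide one, since they constrain $S$ only on average.

The aim of this paper is to settle the status of Eq. (1) for the HK equation, mode by mode. The exponent values are those of Ref. [3]. Our contribution is the pointwise form of the spectrum and the proof that its additive approximation fails.

Several ingredients have precedents. Galilean invariance is used rigorously for the one-dimensional Burgers equation in Ref. [8], and our gradient bound is an averaged version of Oleinik's [9]. Tracking a perturbation by comparing two mean heights follows Ref. [10]. The dyadic martingale decomposition is akin to that of Ref. [11], and bounding correlations by responses to Ref. [12]. Random sweeping goes back to Kraichnan [13], and the role of aspect ratios under SA to Ref. [14].

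Section II states the results and their consequences for one-dimensional PSDs. Section III collects the linear equations that we need. Section IV contains the nonlinear estimates and the comparison with the Gaussian approximation. We conclude in Sec. V.

## II. Anisotropic scaling Ansatz

We consider the HK equation with a flat initial condition,

$$\partial_th=\mathcal Lh-\frac\lambda2\partial_xh^2+\eta,\qquad \mathcal L=\nu_x\partial_x^2+\nu_y\partial_y^2,\qquad h(0,\mathbf r)=0,\tag{2}$$

where $\nu_x,\nu_y>0$ and $\lambda\ne0$. The substrate is periodic, with sides $4\le L_x\le L_y^{5/3}$, which includes squares. The noise is $\eta=\sqrt{2D}\,\rho*\xi$, with $D>0$ and $\xi$ space-time white noise. The short-distance cutoff $\rho$ is a smooth probability density, supported in the unit disk and even in each coordinate.

Write $h(t,\varphi)=\int h(t,\mathbf r)\varphi(\mathbf r)\,d\mathbf r$ and $e_{\mathbf k}=e^{i\mathbf k\cdot\mathbf r}$. For wave vectors allowed by periodicity, define

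$$S(\mathbf k,t)=\frac{\langle|h(t,e_{\mathbf k})|^2\rangle}{L_xL_y},\qquad \omega(\mathbf k)=|k_x|^{6/5}+k_y^2,\qquad T=L_x^{6/5}.$$

The notation $A\lesssim B$ means $A\le CB$, and $A\asymp B$ means that this holds in both directions. Constants may depend on $\nu_x,\nu_y,\lambda,D,\rho$ and on auxiliary exponents such as moment orders. They never depend on times, wave vectors, or system sizes. We prove three results.

**(A) The Ansatz holds up to constants.** There is $k_0>0$ such that, for all $t>0$ and $0<|\mathbf k|\le k_0$,

$$S(\mathbf k,t)\asymp\min\{t,1/\omega(\mathbf k)\}.\tag{3}$$

Moreover, $S\lesssim\max\{1,1/\omega\}$ for all $\mathbf k\neq0$.

**(B) The additive cusp is absent.** If $0<|k_y|\le1$ and $q=|k_x|/|k_y|^{5/3}\le1$, then for all $t>0$,

$$-Cq^2\le k_y^2\,[S(\mathbf k,t)-S(0,k_y,t)]\le Cq^{2/9}.\tag{4}$$

The function $S(0,k_y,t)$ is given exactly by Eq. (7) below.

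**(C) The response is controlled by sweeping.** Add an infinitesimal plane wave to $h$ at time $s$. Let $\chi(\mathbf k;s,\sigma)$ be its mean relative amplitude at time $s+\sigma$. For $1\le\sigma\le T$,

$$\left|\chi-\exp\left[-\nu_yk_y^2\sigma-\tfrac12\lambda^2v(s)k_x^2\sigma^2\right]\right|\lesssim|k_x|\sigma^{5/6},\tag{5}$$

where $v(s)=(L_xL_y)^{-1}\sum_{k_y}S(0,k_y,s)$.

Since the bounds are uniform, they pass to any limit of long times or large sizes.

The PSDs of one-dimensional cuts follow from (A). As in Ref. [2], take $S_x=L_y^{-1}\sum_{|k_y|\le\pi}S$ and $S_y=L_x^{-1}\sum_{|k_x|\le\pi}S$. For $t\ge L_y^2$, Eq. (3) reads $S\asymp1/\omega$. We separate the zero term of each sum and compare the rest with an integral. For small nonzero arguments this gives

$$S_x(k_x)\asymp|k_x|^{-3/5},\qquad S_y(k_y)\asymp|k_y|^{-1/3}+\frac1{L_xk_y^2}.\tag{6}$$

In $S_x$ the zero term is absorbed because $1/L_y\lesssim|k_x|^{3/5}$. In $S_y$ it survives as the last term.

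## III. Linear equations

We set $\lambda=1$ by rescaling $h$. We write $P_t=e^{t\mathcal L}$ and $\|\cdot\|_p=\langle|\cdot|^p\rangle^{1/p}$, with $p\ge2$ arbitrary unless specified.

Equation (2) has a unique global solution that is smooth in space, with finite moments on bounded time intervals. To see this, one subtracts the $\lambda=0$ solution and applies the maximum principle and parabolic regularity. We use these facts only to justify differentiations and to know that the quantities being bounded are finite.

Let $u(t,y)$ be the average of $h$ over $x$. A superscript $\circ$ denotes subtraction of this average, so that $h^\circ=h-u$. The field $u$ obeys a linear equation and is Gaussian, with

$$S(0,k_y,t)=D\hat\rho(0,k_y)^2\,\frac{1-e^{-2\nu_yk_y^2t}}{\nu_yk_y^2},\qquad S(\mathbf 0,t)=2Dt.\tag{7}$$

In particular $\langle u(s,y)^2\rangle=v(s)$. Summing over its modes gives, for $|t-t'|\le2\sigma$,

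$$\|u(t,y)-u(t',y')\|_p\lesssim\gamma(\sigma)\left(1+\frac{|y-y'|}{\sqrt\sigma}\right)^{1/2},\qquad \gamma(\sigma)^2=\frac{\sigma}{L_x\min(\sqrt\sigma,L_y)}.\tag{8}$$

Note that $\gamma(\sigma)\le\sigma^{-1/6}$ for $\sigma\le T$.

An infinitesimal perturbation of $h$ obeys $\partial_t\delta h=\mathcal L\delta h-\partial_x(h\,\delta h)$. This is the Fokker–Planck equation of a particle $\mathbf R=(X,Y)$ with

$$d\mathbf R_t=h(t,\mathbf R_t)\,\mathbf e_x\,dt+d\mathbf W_t.\tag{9}$$

Here $\mathbf W$ is an independent Brownian motion with generator $\mathcal L$, and positions are unfolded to the plane. Brackets include the average over $\mathbf W$, while $E_W$ averages over $\mathbf W$ alone. Two properties are essential. The coordinate $Y$ is independent of the noise. For fixed $\mathbf W$, particles that start in the same row preserve their order in $x$.

Let $f_{s,t}$ be the density at time $t$ of particles with unit density at time $s$. Let $\mathbf R^-_{t'}$, for $t'\le t$, be the trajectory that ends at $\mathbf r$ at time $t$. Run backward, it is a diffusion with generator $\mathcal L-h\partial_x$. Its mean displacement $b_{s,t}(\mathbf r)=E_WX^-_s-x$ therefore satisfies

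$$\partial_tb=\mathcal Lb-hf,\qquad f=1+\partial_xb,\qquad b_{s,s}=0.\tag{10}$$

Let $\mathcal F_s$ denote the noise history up to time $s$, and define

$$H_{s,t}=\langle h(t)|\mathcal F_s\rangle,\qquad K_{s,t}\varphi(\mathbf r)=\langle\varphi(\mathbf R_t)\,|\,\mathcal F_s,\ \mathbf R_s=\mathbf r\rangle .$$

The Clark–Ocone formula [15] states that a Malliavin-differentiable functional of white noise equals its mean plus the Itô integral of its conditionally averaged derivative. It applies to $h(t,\varphi)$ for bounded $\varphi$, because the linearized flow contracts the $L^1$ norm. Thus

$$H_{s,t}(\varphi)-H_{s',t}(\varphi)=\sqrt{2D}\int_{s'}^s\!\!\int(\rho*K_{t',t}\varphi)(\mathbf r)\,\xi(dt',d\mathbf r).\tag{11}$$

The Itô isometry and translation invariance now give

$$S(\mathbf k,t)=2D\int_0^t\langle|g_\sigma|^2\rangle\,d\sigma,\qquad g_\sigma=(\rho*K_{t-\sigma,t}e_{\mathbf k})(\mathbf 0),\qquad |g_\sigma|\le1.\tag{12}$$

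We also use the larger history $\mathcal F_s^+$, which includes the $k_x=0$ part of the noise at all times. The corresponding averages are $H^+$ and $K^+$. Equation (11) holds for them with integrand $(\rho*K^+\varphi)^\circ$.

Finally, we will use the Burkholder inequalities. They bound the $p$-norm of a martingale by a constant times the $p$-norm of the square root of its quadratic variation.

## IV. Nonlinear dynamics: running sand piles

In Secs. IV A–IV C, $\sigma=t-s>0$.

### A. Galilean identities

Let $h^\theta$ be the solution that starts from $h(s)+\theta$ at time $s$, with the same noise. It increases with $\theta$, and $\partial_\theta h^\theta|_{\theta=0}=f_{s,t}$.

The shear $x\to x+\theta(t-s)$ preserves the law of the future noise and leaves its $k_x=0$ part unchanged. Hence, given $\mathcal F^+_s$, the process $h^\theta(t,x,y)$ has the law of $\theta+h(t,x-\theta\sigma,y)$. Differentiating its conditional mean at $\theta=0$ gives

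$$\langle f_{s,t}|\mathcal F_s^+\rangle=1-\sigma\partial_xH^+_{s,t}\ge0.\tag{13}$$

In particular, $\partial_xH^+_{s,t}\le1/\sigma$ and $\partial_xH_{s,t}\le1/\sigma$.

Differentiating the second moment shows that the $x$ average of $\langle hf|\mathcal F_s^+\rangle$ is $u$. Together with Eqs. (10) and (13), this determines both the $x$ derivative and the $x$ average of the conditional mean of $b$:

$$\langle b_{s,t}|\mathcal F_s^+\rangle=-\sigma H^{+\circ}_{s,t}-\int_s^tP_{t-t'}u(t')\,dt'.\tag{14}$$

Averaging further, and using $\langle u(t')|\mathcal F_s\rangle=P_{t'-s}u(s)$, we obtain

$$\langle b_{s,t}|\mathcal F_s\rangle=-\sigma H_{s,t}.\tag{15}$$

### B. Loss of memory

We next show that

$$\|H^\circ_{s,t}(\mathbf r)\|_p\le\|H^{+\circ}_{s,t}(\mathbf r)\|_p\lesssim\sigma^{-1/6}.\tag{16}$$

The first inequality is Jensen's. For the second, let $N<\infty$ be the supremum of $\sigma^{1/6}\|H^{+\circ}_{s,t}\|_p$ over $0\le s<t\le t_0$. If $\sigma\ge T$, Eq. (13) and periodicity give $|H^{+\circ}_{s,t}|\le L_x/\sigma\le\sigma^{-1/6}$.

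For $\sigma<T$, put $a=\sigma^{5/6}$ and $s'=\max(s-\sigma,0)$. Let a bar denote the average over $[x,x+a]$, and let $G$ be either $H^{+\circ}_{s,t}$ or $H^{+\circ}_{s',t}$.

By periodicity and translation invariance, $\langle|G|^{p-1}\partial_xG\rangle=0$. Since $\partial_xG\le1/\sigma$, it follows that $\langle|G|^{p-1}|\partial_xG|\rangle\le2\langle|G|^{p-1}\rangle/\sigma$. Also $|G(x')-G(x)|^p\lesssim\int_x^{x'}|G|^{p-1}|\partial_xG|$. Therefore

$$\|G-\bar G\|_p\lesssim\left(\frac a\sigma\langle|G|^{p-1}\rangle\right)^{1/p}\lesssim\sigma^{-1/6}N^{1-1/p}.$$

To compare the two averages $\bar G$, apply Eq. (11) with $\varphi=a^{-1}\mathbf 1_{[x,x+a]}$ times a probability density in $y$ that is then concentrated at a point. Because $Y$ is Brownian and $\sigma\le L_y^2$, we have $0\le K^+_{t',t}\varphi\lesssim1/(a\sqrt\sigma)$ for $s'\le t'\le s$. By Eq. (13),

$$\int K^+_{t',t}\varphi\,d\mathbf r=1-\frac{t-t'}a\left[H^{+\circ}_{t',t}(x+a,y)-H^{+\circ}_{t',t}(x,y)\right],$$

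which has $p$-norm $\lesssim1+N$. The quadratic variation thus has $p$-norm $\lesssim(1+N)\sqrt\sigma/a=(1+N)\sigma^{-1/3}$.

Now $H^{+\circ}_{s',t}$ either vanishes, if $s'=0$, or has lag $2\sigma$. Collecting the estimates,

$$N\le\max\left\{1,\ 2^{-1/6}N+C(1+N^{1-1/p})\right\}.$$

This bounds $N$ independently of $t_0$ and proves Eq. (16).

### C. Spreading of a perturbation

For a particle that starts from $(x,y)$ at time $s$, we prove

$$\|X_t-x-\sigma u(s,y)\|_p\lesssim(1+\sigma)^{5/6},\qquad\sigma\le T.\tag{17}$$

*Evaluation at a random point.* Let $G$ be a random $L_x$-periodic function with $x+G(x)$ nondecreasing and $\|G(0)\|_n\lesssim\ell$ for every $n$. Let $c$ be a random number such that the law of $(G(\cdot+a),c)$ does not depend on $a$. In our applications, $c$ will depend only on $u$ and $\mathbf W$. Then, for any random $X$ and $0<\delta\le1/2$,

$$\|G(X)\|_p\lesssim\ell\,(1+\|d\|_p/\ell)^\delta,\tag{18}$$

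where $d$ is the distance from $X$ to $c$ modulo $L_x$.

Indeed, each $G(c+j\ell)$ has the law of $G(0)$. Summing $n$th moments with $n\delta>1$ shows that $G^*=\sup_{j\in\mathbb Z}|G(c+j\ell)|(1+|j|)^{-\delta}$ has norms $\lesssim\ell$. Monotonicity gives $|G(X)|\le\ell+G^*(2+d/\ell)^\delta$, and Hölder's inequality yields Eq. (18).

*Mean displacement.* We claim that

$$\|b_{s,t}(\mathbf r)+\sigma u(s,y)\|_p\lesssim\sigma^{5/6},\qquad\sigma\le T.\tag{19}$$

Take $\theta=\sigma^{-1/6}$, and let $b^\theta$ be the mean backward displacement in the field $h^\theta$. It decreases with $\theta$. Hence, by Eq. (10),

$$\theta b_{s,t}\ \ge\ \Psi:=\int_0^\theta b^{\theta'}_{s,t}\,d\theta'=-\frac12\int_s^tP_{t-t'}\left[(h^\theta)^2-h^2\right]dt'.$$

The integral over $[-\theta,0]$ bounds $\theta b_{s,t}$ from above and is treated identically. It thus suffices to show that $\|\Psi+\theta\sigma u(s,y)\|_p\lesssim\sigma^{2/3}$.

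Equations (8), (14), and (16), which also apply to $h^{\theta'}$, give

$$\|\langle\Psi|\mathcal F_s^+\rangle+\theta\sigma u(s,y)\|_p\lesssim\theta\sigma^{5/6}+\theta^2\sigma\lesssim\sigma^{2/3}.$$

For the fluctuation of $\Psi$, suppose that the noise adds $\partial_xJ$ to both solutions at time $t'$. The $x$ antiderivative of $\delta h$ evolves with $\mathcal L-h\partial_x$, so at time $t$ it equals $E_WJ(\mathbf R^-_{t'})$. Consequently,

$$\delta\Psi=-E_W\int_{X^{-,\theta}_{t'}}^{X^-_{t'}}\partial_xJ(x',Y^-_{t'})\,dx'=:-\int\kappa\,\partial_xJ\,d\mathbf r .$$

The periodized indicator of an interval differs from its average by at most one. It follows that $|\kappa^\circ|\lesssim(t-t')^{-1/2}$ and $\int|\kappa^\circ|\le2(b_{t',t}-b^\theta_{t',t})$. By Eq. (14),

$$\langle b_{t',t}-b^\theta_{t',t}|\mathcal F^+_{t'}\rangle=(t-t')\left[\theta+(H^\theta_{t',t})^{+\circ}-H^{+\circ}_{t',t}\right],$$

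which has $p$-norm $\lesssim\sigma^{5/6}$. In the Clark–Ocone formula for $\Psi-\langle\Psi|\mathcal F_s^+\rangle$, the quadratic variation therefore has $p$-norm $\lesssim\sigma^{1/2+5/6}=\sigma^{4/3}$. This proves Eq. (19).

*Spread around the mean.* For the trajectory that ends at $(x,y)$, set $U=u(t,y)$ and

$$\Xi(t')=X^-_{t'}-x+(t-t')U,\qquad m=\sup_{s\le t'\le t}\|\Xi(t')\|_p<\infty.$$

Take $t_1<t_2$ in $[s,t]$, with $\Delta=t_2-t_1$. Given the noise and the increments of $\mathbf W$ on $[t_2,t]$, the mean of $\Xi(t_1)-\Xi(t_2)$ is

$$\beta(t_1,t_2)=b_{t_1,t_2}(\mathbf R^-_{t_2})+\Delta U.$$

Apply Eq. (18) to $G=b_{t_1,t_2}(\cdot,Y^-_{t_2})+\Delta U$, with $c=x-(t-t_2)U$ and $\delta=1/5$. Since $Y^-$ is independent of the noise, Eqs. (8) and (19) allow $\ell=\Delta^{5/6}$. Thus

$$\|\beta\|_p\lesssim\Delta^{5/6}+\Delta^{2/3}m^{1/5}.$$

Split $[t',t]$ into $2^j$ equal intervals, and let $\Sigma_j$ be the sum of $\beta$ over them. Read backward in time, $\Sigma_{j+1}-\Sigma_j$ is a sum of $2^j$ martingale differences. Hence

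$$\|\Sigma_{j+1}-\Sigma_j\|_p\lesssim2^{j/2}\left[(2^{-j}\sigma)^{5/6}+(2^{-j}\sigma)^{2/3}m^{1/5}\right],$$

which is summable in $j$. As $j\to\infty$, $\Sigma_j$ tends to $\Xi(t')$ minus its Brownian part, because the error is a sum of $2^j$ martingale differences of size $O(2^{-j})$. Therefore $m\lesssim\sigma^{1/2}+\sigma^{5/6}+\sigma^{2/3}m^{1/5}$, which gives $m\lesssim(1+\sigma)^{5/6}$.

*Forward trajectories.* Now let the particle start at $(x,y)$. Let $G(x')$ be the value of $\Xi(s)$ for the trajectory that ends at $(x',Y_t)$. The forward and backward flows are inverse to each other, so

$$X_t-x-\sigma u(t,Y_t)=-G(X_t).$$

Apply Eq. (18) with $c=x+\sigma u(t,Y_t)$ and $\ell=(1+\sigma)^{5/6}$. Here $d\le|G(X_t)|$, so that $\|G(X_t)\|_p\lesssim\ell$. By Eq. (8) we may replace $u(t,Y_t)$ with $u(s,y)$, and Eq. (17) follows.

Result (C) is now immediate. We have $\chi=\langle e^{i\mathbf k\cdot(\mathbf R_{s+\sigma}-\mathbf R_s)}\rangle$. Replacing the $x$ displacement by $\sigma u(s,y)$ costs $O(|k_x|\sigma^{5/6})$. The variable $u(s,y)$ is Gaussian and independent of $Y$, which gives Eq. (5).

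### D. Structure factor: long lags

For $k_x=0$, results (A) and (B) follow from Eq. (7). Fix $\mathbf k$ with $k_x\ne0$ and put $\tau=\max(1,1/\omega)$, so that $\tau\le T$. The central estimate is

$$I(\sigma):=\int_\sigma^{\min(2\sigma,t)}\langle|g_{\sigma'}|^2\rangle\,d\sigma'\lesssim\tau\,(\tau/\sigma)^{1/3},\qquad\tau\le\sigma\le t.\tag{20}$$

We first reduce it to a local quantity, and then use the oscillation of the plane wave.

*Moving frame.* Set $s=t-\sigma$, $s'=\max(t-2\sigma,0)$, and $U=u(s',0)$. For $t'\ge s'$, replace $h$ by $h(t',x+(t'-t)U,y)-U$. Because $U$ is known at time $s'$, the new field solves the same equation with a noise of the same law. Because $U$ is invariant under $x$ translations, the shift changes neither $\langle|g_{\sigma'}|^2\rangle$ nor the preceding estimates, with $u-U$ in place of $u$.

Write $\gamma=\gamma(\sigma)$ and $\Theta(y)=(1+|y|/\sqrt\sigma)^{1/2}$, measuring distances periodically. In the new frame, Eqs. (8), (16), and (17) give

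$$\|u(t',y)\|_p\lesssim\gamma\Theta(y),\qquad\|H_{s,t'}(\mathbf r)\|_p\lesssim(t'-s)^{-1/6}+\gamma\Theta(y),\tag{21}$$

$$\|X_t-x\|_p\lesssim\sigma^{5/6}\Theta(y)\qquad\text{if }\sigma\le T/2.\tag{22}$$

The last bound holds for particles that start from $(x,y)$ at any time in $[s',t]$.

*Localization.* Define

$$M=(\sigma/\tau)^{1/21},\qquad\ell_x=M\sigma^{5/6},\qquad\ell_y=M\sigma^{1/2},\qquad\Lambda=\{|x|\le\ell_x,\ |y|\le\ell_y\}.$$

Choose a smooth periodic window $w=w_x(x)w_y(y)$ with values in $[0,1]$. If $L_i\le8\ell_i$, take $w_i\equiv1$. Otherwise, $w_i$ equals one within $3\ell_i$ of the origin, vanishes beyond $4\ell_i$, and has $n$th derivative $O(\ell_i^{-n})$. Whenever $w_x\not\equiv1$, we have $\sigma\le T/2$. The area of $\Lambda$ on the substrate satisfies

$$|\Lambda|\lesssim M^2\sigma^{4/3},\qquad|\Lambda|\gamma^2\lesssim M^2\sigma.\tag{23}$$

Let $\varphi=we_{\mathbf k}$. By Eq. (22) and the Gaussian law of $Y$, a particle that starts within unit distance of $\Lambda$ ends outside $\{w=1\}$ with probability $\lesssim M^{-n}$, for any $n$. On $\Lambda$, the mean square difference between $\rho*K\varphi$ and $\rho*Ke_{\mathbf k}$ is therefore $\lesssim M^{-n}$.

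Apply the Itô isometry to Eq. (11) and restrict the space integral to $\Lambda$. Since the left side of Eq. (11) has a smaller mean square than $H_{s,t}(\varphi)$, we get

$$I(\sigma)\lesssim|\Lambda|^{-1}\|H_{s,t}(\varphi)\|_2^2+\sigma M^{-n}.\tag{24}$$

We will show that, for any $n$,

$$\sigma\|H_{s,t}(\varphi)\|_2\lesssim|\Lambda|\left[M^{5/2}(\tau^{5/6}+\tau\gamma)+M^{-n}(\sigma^{5/6}+\sigma\gamma)\right].\tag{25}$$

Equations (23)–(25) then give

$$I(\sigma)\lesssim M^7\left(\tau^{5/3}\sigma^{-2/3}+\tau^2/\sigma\right)+\sigma M^{2-n},$$

which implies Eq. (20) for $n=30$.

*Oscillation along $x$.* Suppose that $|k_x|^{6/5}\ge k_y^2$, so that $1/|k_x|\lesssim\tau^{5/6}$. Equation (13) implies $|\partial_xH|\le2/\sigma-\partial_xH$. Integrating by parts, first on $e_{\mathbf k}$ and then in this bound, we find

$$|H_{s,t}(\varphi)|\le\frac2{|k_x|}\int\left(\frac w\sigma+|H_{s,t}||\partial_xw|\right)d\mathbf r.$$

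If $\partial_xw\not\equiv0$, Eq. (21) gives $\|H_{s,t}\|_2\lesssim M^{1/2}\sigma^{-1/6}$ on the support of $w$. Also $\int|\partial_xw|\lesssim|\Lambda|/\ell_x$. Hence $\sigma\|H_{s,t}(\varphi)\|_2\lesssim|\Lambda|\tau^{5/6}$, which implies Eq. (25).

*Oscillation along $y$.* Suppose instead that $k_y^2>|k_x|^{6/5}$, so that $k_y^2\tau\ge1/2$. Put $t'=t-M\tau\ge s$. We use the exact identity

$$\sigma H_{s,t}(\varphi)=(t'-s)H_{s,t'}(P_{M\tau}\varphi)+\Big\langle\int d\mathbf r\int_0^{A}\varphi(X_t-a,Y_t)\,da\,\Big|\,\mathcal F_s\Big\rangle.\tag{26}$$

Here the particle starts from $\mathbf r$ at time $s$, and $A=\int_{t'}^th(t'',\mathbf R_{t''})\,dt''$ is its drift during the final interval.

To derive Eq. (26), solve Eq. (10) from $t'$ to $t$ and use Eq. (15). The source term is

$$\int d\mathbf r\,E_W\int_{t'}^t(h\,P_{t-t''}\varphi)(t'',\mathbf R_{t''})\,dt''.$$

Take $\Phi$ on the plane with $\partial_x\Phi=\varphi$. Itô's formula for $(P_{t-t''}\Phi)(\mathbf R_{t''})$ turns the inner average into

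$$E_W[\Phi(\mathbf R_t)-(P_{M\tau}\Phi)(\mathbf R_{t'})]=E_W[\Phi(\mathbf R_t)-\Phi(\mathbf R_t-A\mathbf e_x)],$$

which proves the identity.

In the first term of Eq. (26), integrate repeatedly by parts in $y$ inside $P_{M\tau}\varphi$. Derivatives fall on the heat kernel or on $w_y$, and $\ell_y\ge\sqrt{M\tau}$. Each integration thus gains a factor $(|k_y|\sqrt{M\tau})^{-1}\lesssim M^{-1/2}$. Hence $\int|P_{M\tau}\varphi|\Theta\,d\mathbf r\lesssim M^{-n}|\Lambda|$ for any $n$. With Eq. (21), this accounts for the second term of Eq. (25).

To bound $A$, divide $[t',t]$ into $\lceil M\rceil$ intervals of length at most $\tau$. For one of them, $[t_1,t_2]$, let $G(x')$ be the $x$ displacement of the particle that starts from $(x',Y_{t_1})$. Equations (17) and (21) allow us to use Eq. (18) with

$$\ell=(\tau^{5/6}+\tau\gamma)\Theta(y),\qquad c=x+(t_1-s)u(s,y),\qquad\delta=1/21.$$

The distance from $X_{t_1}$ to $c$ has norms $\lesssim\sigma^{5/6}$. This follows from Eq. (17) if $\sigma\le T$, and from $L_x\le\sigma^{5/6}$ otherwise. Thus $\|G(X_{t_1})\|_p\lesssim M\ell$. Adding the intervals and removing the Brownian part gives $\|A\|_p\lesssim M^2\ell$.

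Let $E$ be the event that the segment of integration in Eq. (26) meets the support of $w$. If $w_x\not\equiv1$, then $\gamma\le\tau^{-1/6}$ and $M^2\tau^{5/6}\le\sigma^{5/6}$. By Eq. (22), $|X_t-x|+|A|$ then has norms $\lesssim\ell_x(1+|y|/\ell_y)^{1/2}$. Combining this with the Gaussian law of $Y_t$ gives

$$\operatorname{Prob}(E)\lesssim(1+|x|/\ell_x)^{-n}(1+|y|/\ell_y)^{-n}$$

for any $n$. In a direction where the window is constant, the corresponding factor is of order one and needs no argument.

The second term of Eq. (26) therefore has $2$-norm at most

$$\int\|A\|_4\operatorname{Prob}(E)^{1/4}\,d\mathbf r\lesssim M^{5/2}|\Lambda|(\tau^{5/6}+\tau\gamma).$$

This completes the proof of Eqs. (25) and (20).

Summing Eq. (20) over dyadic lags gives

$$\int_\sigma^t\langle|g_{\sigma'}|^2\rangle\,d\sigma'\lesssim\tau(\tau/\sigma)^{1/3},\qquad\tau\le\sigma\le t.\tag{27}$$

Together with $|g|\le1$, this proves the upper bounds in (A).

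### E. Structure factor: short lags

We return to the original frame, and take $|k_y|\le1$ and $\sigma\le\min(t,T)$. Start a particle at time $t-\sigma$ from a point distributed according to $\rho$. Put $U=u(t-\sigma,0)$ and $X'=X_t-\sigma U$. Then $\|X'\|_2\lesssim(1+\sigma)^{5/6}$ by Eqs. (8) and (17), and

$$\tilde g_\sigma:=e^{-ik_x\sigma U}g_\sigma=\langle e^{ik_yY_t}e^{ik_xX'}|\mathcal F_{t-\sigma}\rangle.$$

Without the factor $e^{ik_xX'}$, this average equals $g^0_\sigma=\hat\rho(0,k_y)e^{-\nu_yk_y^2\sigma}$, where $\hat\rho(0,k_y)\ge\cos1>1/2$. Hence $\|\tilde g_\sigma-g^0_\sigma\|_2\lesssim|k_x|(1+\sigma)^{5/6}$.

The symmetry $(x,h)\to(-x,-h)$ gives $(X',Y_t)$ the same law as $(-X',Y_t)$. The term linear in $k_x$ therefore drops out of the mean, leaving $|\langle\tilde g_\sigma\rangle-g^0_\sigma|\lesssim k_x^2(1+\sigma)^{5/3}$. Expanding the square,

$$-Cg^0_\sigma\,k_x^2(1+\sigma)^{5/3}\le\langle|g_\sigma|^2\rangle-(g^0_\sigma)^2\le Ck_x^2(1+\sigma)^{5/3}.\tag{28}$$

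If $k_0$ and $c_1$ are small enough constants, Eq. (28) keeps $\langle|g_\sigma|^2\rangle$ bounded away from zero for $|\mathbf k|\le k_0$ and $\sigma\le\min(t,c_1/\omega)$. With Eq. (12), this completes (A).

For (B), note that $2D\int_0^t(g^0_\sigma)^2d\sigma=S(0,k_y,t)$. Integrating the left inequality in Eq. (28) up to $\min(t,T)$ gives

$$k_y^2[S(\mathbf k,t)-S(0,k_y,t)]\ge-Cq^2-Ce^{-2\nu_yk_y^2T}.$$

The exponential is $\lesssim(k_y^2T)^{-5/3}\le q^2$, since $|k_x|\ge2\pi/L_x$.

For the upper bound, split Eq. (12) at $\sigma_*=k_y^{-2}q^{-2/3}$, which satisfies $\tau\le\sigma_*\le T$. By Eq. (28), shorter lags exceed their $k_x=0$ contribution by at most $Ck_x^2\sigma_*^{8/3}=Ck_y^{-2}q^{2/9}$. By Eq. (27), longer lags contribute at most $C\tau(\tau/\sigma_*)^{1/3}\lesssim k_y^{-2}q^{2/9}$. This proves (B).

### F. Comparison with the Gaussian approximation

Let $S_\infty$ be any limit point of $S$ as time and size tend to infinity. Suppose that an additive formula were asymptotically exact, meaning that

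$$S_\infty(\mathbf k)\,(a|k_x|^n+b|k_y|^m)\to1\qquad\text{as }\mathbf k\to0,$$

for some positive constants $a,b,n,m$.

Result (A) forces $n=6/5$ and $m=2$. Along a curve of fixed $q$, we would then have $k_y^2S_\infty\to1/(b+aq^{6/5})$. Letting $q\to0$ in Eq. (4) forces $b=\nu_y/D$. The left inequality in Eq. (4) becomes

$$\frac1{b+aq^{6/5}}\ge\frac1b-Cq^2,$$

which is false for small $q$. Thus no member of the family of linear equations in Ref. [2], with any coefficients, reproduces the asymptotic HK spectrum. The relative error does not vanish at long wavelengths.

The dynamics differ more strongly. Take a square of side $L\to\infty$ at age $s=\alpha L^2$, with $\alpha>0$ fixed. By Eq. (7),

$$v(s)\to v_*=2D\alpha+\frac D{\nu_y}\sum_{j\ne0}\frac{1-e^{-8\pi^2\nu_y\alpha j^2}}{4\pi^2j^2}>0.$$

For $k_y=0$, $k_x\to0$, and $\sigma=\hat\sigma/|k_x|$ with $\hat\sigma$ fixed, the error in Eq. (5) is $O(|k_x|^{1/6})$. Hence

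$$\chi\to\exp\left(-\tfrac12\lambda^2v_*\hat\sigma^2\right).\tag{29}$$

The response decays with dynamic exponent $1$. On the same time scale, the response of the Gaussian approximation tends to one.

Pinning the mean height does not remove this effect. Pinning amounts to a time-dependent Galilean transformation, which only deletes the term $2D\alpha$. The remaining variance tends to $D/(12\nu_y)$ as $\alpha\to\infty$.

Finally, Eq. (6) accounts for a raised first point of $S_y$, like that reported in Ref. [2]. The additional term vanishes at fixed $k_y$ as $L\to\infty$. On a square, however, it dominates for $|k_y|\ll L^{-3/5}$, a range that contains of order $L^{2/5}$ modes. At the lowest mode it exceeds the scaling term by a factor of order $L^{2/3}$. Larger squares therefore enhance the anomaly, whereas on substrates with $L_x=L_y^{5/3}$ the term never dominates.

## V. Discussion and conclusions

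For the HK equation, Ansatz (1) is correct as a two-sided estimate at every small wave vector, both during growth and after saturation. It is incorrect as an asymptotic formula for the crossover between the two axes. The reason is that a perturbation spreads as $\sigma^{5/6}$ with finite moments, so its effect on the lower bound is quadratic in $k_x$. The Gaussian approximation obtains the same exponent from a Lévy kernel, which produces the spurious term $|k_x|^{6/5}$.

For data analysis, these results justify reading the exponents from axial cuts of the two-dimensional PSD. They also show that an additive fit cannot capture the full crossover. On periodic squares, the $k_x=0$ modes should be removed before computing $S_y$, and the response should be measured in the locally advected frame of Eq. (17).

Several questions remain open. We have not proved that $k_y^2S_\infty$ converges to a single scaling function of $q$, and we do not claim that the exponent $2/9$ in Eq. (4) is optimal. Equation (29) concerns the response, not the two-time correlation function. The proofs also rely on the absence of a transverse nonlinear current, so they do not cover the flocking equations of Ref. [6].
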